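\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{opques}[thm]{Open Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Uniformly bounded bases]{On uniformly bounded bases of polynomials and spherical harmonics}
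\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on every sphere $S^{2n+1}$, the holomorphic homogeneous polynomials of degree $k$ and the spherical harmonics of degree $k$ both have orthonormal bases that are bounded independently of $k$. The first statement settles in all dimensions a problem which Bourgain solved in $\C^2$ and $\C^3$, and it extends to all positive line bundles. The second shows that a manifold with a uniformly bounded orthonormal eigenbasis need not be flat, which answers a question of Toth and Zelditch. Both proofs rest on vector-valued recursions with pointwise orthogonal increments.
\end{abstract}

\maketitle

\section{Introduction}

For $n\ge1$, let $\Sph:=S^{2n+1}$ be the unit sphere of $\C^{n+1}=\R^{2n+2}$ with its invariant probability measure. Let $\calP_k$ be the space of holomorphic homogeneous polynomials of degree $k$, and let $\calH_k$ be the space of real spherical harmonics of degree $k$. Both carry the inner product of $L^2(\Sph)$.

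This paper is devoted to the following problem.

\begin{opques}\label{ques}
Is there a constant $C=C(n)$ such that, for every $k$, the space
$$
\textnormal{(a)}\ \ \calP_k, \qquad\qquad \textnormal{(b)}\ \ \calH_k
$$
has an orthonormal basis $\{f_j\}$ with $\sup_{\Sph}|f_j|\le C$ for all $j$?
\end{opques}

Part (a) goes back to Bourgain's 1985 work on the ball algebra \cite{Bourgain1985}. Its version for line bundles is discussed by Shiffman \cite{Shiffman2015} and by Marzo and Ortega-Cerd\`a \cite{MOC2015}. Part (b) is a test case for a question of Toth and Zelditch \cite{TZ2002}: must a compact Riemannian manifold be flat if it has a uniformly bounded orthonormal basis of Laplace eigenfunctions?

Let us first put the problem in vector-valued form. If $\{f_j\}_{j=1}^d$ is any orthonormal basis of $\calP_k$ or $\calH_k$, then $\sum_j|f_j|^2$ does not depend on the basis. It is therefore invariant under the unitary group, and so
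\begin{equation}\label{constant}
\sum_{j=1}^d|f_j(x)|^2=d,\qquad x\in\Sph.
\end{equation}
The question is whether one rotation of the vector $(f_1,\dots,f_d)$ can bring all its coordinates down to the average size, at all points at once. No smaller order is possible, since $\|f_j\|_\infty\ge\|f_j\|_2=1$.

Our main result gives a \emph{positive} answer to both parts.

\begin{thm}\label{main}
For every $n\ge1$ there is $C=C(n)$ such that, for every $k\ge0$, each of $\calP_k$ and $\calH_k$ has an orthonormal basis $\{f_j\}$ with
$$
|f_j(x)|\le C\qquad\text{for all $j$ and all $x\in\Sph$}.
$$
In particular, $L^2(S^{2n+1})$ has a uniformly bounded orthonormal basis of Laplace eigenfunctions.
\end{thm}

The assertion on $\calP_k$ needs no symmetry. It is a special case of the next theorem.

\begin{thm}\label{bundle}
Let $M$ be a compact complex manifold of dimension $n$ with a smooth volume form, and let $L\to M$ be a holomorphic line bundle with a smooth Hermitian metric. There is a constant $C$ such that, whenever $k\ge1$ and $H^0(M,L^k)\ne0$, this space has an orthonormal basis $\{s_j\}$ with
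$$
\sup_M|s_j|^2\le\frac{Ck^n}{\dim H^0(M,L^k)}\qquad\text{for all }j.
$$
If $L$ is positive, the right side is bounded independently of $k$.
\end{thm}

These results belong to the study of \emph{flat} elements in spaces of polynomials and eigenfunctions. Ryll and Wojtaszczyk \cite{RW1983} found one bounded unit vector in each $\calP_k$. Bourgain constructed bounded bases of $\calP_k$ for $n=1$, using Rudin--Shapiro signs \cite{Bourgain1985}, and later for $n=2$ \cite{Bourgain2016}. For positive line bundles, Shiffman \cite{Shiffman2015} obtained bounded orthonormal systems spanning a fixed proportion of the space. Marzo and Ortega-Cerd\`a \cite{MOC2015} raised the proportion to $1-\varepsilon$, with a bound depending on $\varepsilon$. For full bases of $\calH_k$, the best earlier bound that we know is $O(\sqrt{\log k})$, which comes from random bases; see VanderKam \cite{VanderKam1997} and Burq and Lebeau \cite{BL2013}.

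Toth and Zelditch \cite{TZ2002} proved flatness under quantum integrability hypotheses. Theorem~\ref{main} shows that the existence of one bounded eigenbasis does not suffice. It says nothing about manifolds on which \emph{all} normalized eigenfunctions are uniformly bounded, and it leaves open the case of even-dimensional spheres.

The constructions of \cite{Shiffman2015,MOC2015} orthonormalize a family of well separated peak sections. They give no control on the orthogonal complement of this family, and the bounds degenerate as the complement shrinks. What is needed is that the reproducing kernel of the complement be small at \emph{every} point, while a count of dimensions shows only that it is small on average.

Our approach formally resembles a construction of Hu, Xiao and Zhou \cite{HXZ2026}. To produce two Bloch functions whose joint growth at every point matches the growth of the integral means, they run a Szeg\H{o}-type recursion
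\begin{equation}\label{scheme}
{\bf F}_{j+1}={\bf F}_j+{\bf G}_{j+1},\qquad \langle{\bf F}_j(x),{\bf G}_{j+1}(x)\rangle=0\quad\text{for all }x,
\end{equation}
with uniformly controlled vector-valued increments, and follow $|{\bf F}_j(x)|^2$ at each point by Pythagoras' theorem. Our recursions can be written in the form \eqref{scheme}, with ${\bf F}_j(x)$ equal to the part of the reproducing kernel at $x$ that has been captured after $j$ steps. In \cite{HXZ2026} the increments are given explicitly by reciprocal polynomials. We have no such formula, and most of our work goes into choosing them. The resulting bases have sup norms that are bounded in mean square. A dyadic recursion due to Olevski\u{\i} \cite{Olevskii1975} then makes the bound uniform.

Section~\ref{sec2} develops the recursion in an abstract Hilbert space. It shows that every $d$-dimensional subspace of $\R^N$ or $\C^N$ has an orthonormal basis with entries $O(d^{-1/2})$. Section~\ref{sec3} deduces Theorem~\ref{bundle}. Section~\ref{sec4} treats spherical harmonics by a recursion over scales in the space of great circles, and finishes the proof of Theorem~\ref{main}.

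The notation $a\lesssim b$ means $a\le Cb$, and $a\simeq b$ means $a\lesssim b\lesssim a$. The constants are absolute in Section~\ref{sec2}, depend on the fixed geometric data in Section~\ref{sec3}, and depend only on $n$ in Section~\ref{sec4}. Balls are closed.

\section{Vector-valued recursion with orthogonal increments}\label{sec2}

In this section Hilbert spaces are finite-dimensional, real or complex, and their norm is written $|\cdot|$.

\subsection{From mean-square bounds to uniform bounds}

The recursion in the next proof generates Olevski\u{\i}'s matrices \cite{Olevskii1975}. Ovsepian and Pe\l czy\'nski \cite{OP1975} used them in the same way to absorb a large vector among many small ones.

\begin{lem}\label{absorb}
Let $\|\cdot\|$ be a seminorm on a Hilbert space $H$ of dimension $d$. If some orthonormal basis satisfies $\sum_j\|e_j\|^2\le A^2d$, where $A>0$, then $H$ has an orthonormal basis with $\|f_j\|\le7A$ for all $j$.
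\end{lem}

\begin{proof}
We may take $A=1$. Call $e_j$ good if $\|e_j\|\le2$, and bad otherwise. At least $3d/4$ of the vectors are good. For a bad vector $e$, let $m\ge1$ be least with $2^m\ge\|e\|^2/4$. Then $2^m<\|e\|^2/2$, so these numbers $2^m$ add up to at most $d/2$. Hence we can reserve $2^m-1$ good vectors for each bad $e$, with no vector reserved twice.

Start with the family $\{e\}$. Replace every member $f$ of the current family by the pair
$$
\frac{f+g}{\sqrt2},\qquad\frac{f-g}{\sqrt2},
$$
using a fresh reserved vector $g$ for each $f$. After $m$ rounds we have an orthonormal basis of the span of $e$ and its reserved vectors. Each of its members has seminorm at most
$$
2^{-m/2}\|e\|+2\sum_{l\ge1}2^{-l/2}\le2+2(1+\sqrt2)<7.
$$
Do this for every bad vector, and keep the unused good ones.
\end{proof}

\subsection{The choice of one increment}

We need a unit vector on which given functionals are uniformly small, but which still captures a fair share of their weighted mass. For $\kappa=1$, the following lemma is close to a theorem of Ball and Prodromou \cite{BP2009}. The gain for small $\kappa$ is essential here.

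\begin{lem}\label{increment}
Let $W$ be a Hilbert space of dimension $m\ge1$, and let $0\le\kappa\le1$. Suppose that $u_1,\dots,u_N\in W$ satisfy $|u_i|^2\le\kappa$ and $\sum_i|\langle x,u_i\rangle|^2\le|x|^2$ for all $x\in W$. Then, for any weights $\lambda_i\ge0$, there is a unit vector $e\in W$ with
$$
\max_i|\langle e,u_i\rangle|^2\lesssim\frac{\sqrt\kappa}{m}
\qquad\text{and}\qquad
\sum_i\lambda_i|\langle e,u_i\rangle|^2\ge\frac1{5m}\sum_i\lambda_i|u_i|^2.
$$
\end{lem}

\begin{proof}
The complex case follows from the real one, applied in real dimension $2m$ to the vectors $u_i$ and $\ii u_i$. So let $W$ be real. We may assume that $\kappa>0$ and that no $u_i$ is zero.

Put $h(s):=\bigl(1-(|s|-1)_+^3\bigr)_+^3$. This function is even, log-concave and $C^2$. It equals $1$ on $[-1,1]$ and is positive exactly on $(-2,2)$. On the latter interval, $\phi:=-(\log h)''$ satisfies $0\le h\phi\le C_0$ for an absolute constant $C_0\ge1$. Let $t:=(4C_0\kappa)^{1/4}$, so that $t^2\ge2\kappa$. Let $X$ be a random vector in $W$ with density
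$$
p(x)=\text{const}\cdot\ee^{-|x|^2/2}\prod_ih\bigl(\langle x,u_i\rangle/t\bigr).
$$
It takes values in the symmetric convex set $\mathcal B:=\{x:\max_i|\langle x,u_i\rangle|\le2t\}$. We claim that
\begin{equation}\label{cov}
\tfrac12\le\E\langle X,a\rangle^2\le1\qquad\text{for every unit vector }a\in W.
\end{equation}

We use Pr\'ekopa's theorem \cite{Prekopa1973} that marginals of log-concave functions are log-concave. It shows that the density of $\langle X,a\rangle$ is the standard Gaussian density times an even log-concave function. Such a function is nonincreasing in $|s|$, which gives the upper bound in \eqref{cov}.

Likewise, $\langle X,u_i\rangle$ has density proportional to $\gamma(s)h(s/t)q(s)$, where $\gamma$ is the centered Gaussian density of variance $|u_i|^2$ and $q$ is even and nonincreasing in $|s|$. Recall that $\phi=0$ on $[-1,1]$. Comparing $q(s)$ with $q(t)$ and using Chebyshev's inequality, we get
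$$
\E\,\phi\bigl(\langle X,u_i\rangle/t\bigr)\le C_0\frac{\int_{|s|>t}\gamma}{\int_{|s|\le t}\gamma}\le\frac{2C_0\kappa}{t^2}\le t^2.
$$
(If $q(t)=0$, the left side vanishes.) The density $p$ is $C^2$ and decays rapidly with its derivatives, so $\int\partial_a^2p=0$. Therefore
$$
\int_{p>0}\frac{(\partial_ap)^2}{p}=-\int_{p>0}p\,\partial_a^2\log p
=1+\frac1{t^2}\sum_i\langle a,u_i\rangle^2\,\E\,\phi\bigl(\langle X,u_i\rangle/t\bigr)\le2.
$$
As in the Cram\'er--Rao inequality, integration by parts and the Cauchy--Schwarz inequality now give
$$
1=-\int\langle x,a\rangle\,\partial_ap\le\bigl(2\,\E\langle X,a\rangle^2\bigr)^{1/2}.
$$
This proves \eqref{cov}.

Let $Q(x):=\sum_i\lambda_i\langle x,u_i\rangle^2$ and $\tau:=\sum_i\lambda_i|u_i|^2$. By \eqref{cov}, we have $\E Q(X)\ge\tau/2$ and $m/2\le\E|X|^2\le m$. Hence there are $y,y'\in\mathcal B$ with
$$
Q(y)\ge\frac\tau4\Bigl(1+\frac{|y|^2}m\Bigr),\qquad|y'|^2=\frac m2.
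$$
If $|y|^2\ge m/8$, put $x:=y$. Otherwise put $x:=y\pm y'$, with the sign chosen so that $Q(x)\ge Q(y)$; then $m/8\le|x|^2\le9m/8$. In both cases $x\in2\mathcal B$, $|x|^2\ge m/8$ and $Q(x)\ge\tau|x|^2/(5m)$. Take $e:=x/|x|$.
\end{proof}

\subsection{The recursion and its pointwise growth}

Let $H$ be a Hilbert space of dimension $d$, and let $v_1,\dots,v_N\in H$ satisfy
\begin{equation}\label{bessel}
\sum_{i=1}^N|\langle x,v_i\rangle|^2\le|x|^2,\qquad x\in H.
\end{equation}
Then $|v_i|\le1$ and $\sum_i|v_i|^2\le d$. Assume for now that $d$ exceeds a large absolute constant, and put $p:=\lceil\log d\rceil$. We build an orthonormal basis $e_1,\dots,e_d$ together with $H$-valued functions ${\bf F}_j$ on $\{1,\dots,N\}$.

\begin{alg}\label{alg1}
\begin{enumerate}
\item[$\bullet$] Set ${\bf F}_0:=0$.
\item[$\bullet$] Suppose that $j<d$ and that $e_1,\dots,e_j$ and ${\bf F}_j$ have been chosen. Put
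$$
u_i:=v_i-{\bf F}_j(i),\qquad\kappa_j(i):=|u_i|^2,\qquad\kappa_j:=\max_i\kappa_j(i).
$$
Let $\lambda_i:=\kappa_j(i)^{p-1}$ if $\kappa_j(i)\ge d^{-1/4}$, and $\lambda_i:=0$ otherwise. Let $e_{j+1}$ be given by Lemma~\ref{increment} in $W:=\{e_1,\dots,e_j\}^\perp$, with $\kappa=\kappa_j$. Set
$$
{\bf G}_{j+1}(i):=\langle v_i,e_{j+1}\rangle e_{j+1},\qquad{\bf F}_{j+1}:={\bf F}_j+{\bf G}_{j+1}.
$$
\end{enumerate}
\end{alg}

The lemma applies because $u_i$ is the orthogonal projection of $v_i$ onto $W$.

\begin{prop}\label{growth}
Let $0\le j<d$ and $m:=d-j$. For every $i$:
\begin{enumerate}
\item[(i)] $\langle{\bf F}_j(i),{\bf G}_{j+1}(i)\rangle=0$ and $|{\bf G}_{j+1}(i)|^2\lesssim\sqrt{\kappa_j}/m$;
\item[(ii)] $|v_i|^2-|{\bf F}_j(i)|^2=\kappa_j(i)\lesssim(m/d)^{1/10}+d^{-1/20}$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (i) and the identity in (ii) hold by construction. They show that $\kappa_{j+1}(i)=\kappa_j(i)-y_i$, where $y_i:=|{\bf G}_{j+1}(i)|^2$. Define
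$$
S_j:=\sum_i\kappa_j(i)^p,\qquad\varepsilon:=d\cdot d^{-(p-1)/4}.
$$
Then $S_0\le d$, and the indices with $\lambda_i=0$ contribute at most $\varepsilon$ to $S_j$.

Suppose that $m\ge\sqrt d$. By (i), $y_i\lesssim d^{-1/2}$. Since $d$ is large, $py_i\le\kappa_j(i)$ whenever $\lambda_i>0$. We have $(1-s)^p\le1-ps/2$ for $0\le ps\le1$, so Lemma~\ref{increment} yields
$$
S_{j+1}\le S_j-\frac p2\sum_i\lambda_iy_i\le S_j-\frac p{10m}(S_j-\varepsilon).
$$
Iterating, we find that, as long as $m\ge\sqrt d$,
$$
\kappa_j^p\le S_j\le\varepsilon+d\prod_{l=m+1}^d\Bigl(1-\frac p{10l}\Bigr)\le\varepsilon+d\Bigl(\frac{m+1}{d+1}\Bigr)^{p/10}.
$$
Since $d^{1/p}\le\ee$, this gives $\kappa_j\lesssim d^{-1/4}+(m/d)^{1/10}$. The range $m<\sqrt d$ follows because $\kappa_j$ is nonincreasing in $j$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{flat}
If $\dim H=d\ge1$ and \eqref{bessel} holds, then $H$ has an orthonormal basis $\{f_j\}$ with
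$$
|\langle f_j,v_i\rangle|\lesssim d^{-1/2}\qquad\text{for all }i,j.
$$
In particular, every $d$-dimensional subspace of $\R^N$ or $\C^N$ has an orthonormal basis all of whose entries are $O(d^{-1/2})$.
\end{thm}

\begin{proof}
For bounded $d$ any basis will do. For large $d$, consider the seminorm $\|x\|:=\max_i|\langle x,v_i\rangle|$. By Proposition~\ref{growth},
$$
\sum_{j=1}^d\|e_j\|^2\lesssim\sum_{m=1}^d\frac1m\Bigl(\Bigl(\frac md\Bigr)^{1/20}+d^{-1/40}\Bigr)\lesssim1.
$$
Apply Lemma~\ref{absorb}. For the last assertion, let the $v_i$ be the projections of the coordinate vectors onto the subspace.
\end{proof}

\section{Proof of Theorem \ref{bundle}}\label{sec3}

Fix a Riemannian metric on $M$. Near each $x\in M$ choose holomorphic coordinates centered at $x$ and a holomorphic frame of $L$ of length $\ee^{-\varphi}$. Multiplying the frame by the exponential of an affine function, we arrange that $|\varphi(z)|\lesssim|z|^2$ and $|\nabla\varphi(z)|\lesssim|z|$. By compactness, all these choices can be made with bounds uniform in $x$.

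For $s\in H^0(M,L^k)$ we have locally $|s|=|f|\ee^{-k\varphi}$ with $f$ holomorphic. For $|z|\lesssim k^{-1/2}$, the factor $\ee^{-k\varphi}$ is comparable to $1$ and has gradient $O(\sqrt k)$. The sub-mean value inequality and Cauchy's estimate therefore give
\begin{equation}\label{bernstein}
|s(x)|^2\lesssim k^n\int_{B(x,k^{-1/2})}|s|^2,\qquad\Lip(|s|)\le C_1\sqrt k\,\sup_M|s|.
\end{equation}

Let $\{x_i\}$ be a maximal $(2C_1\sqrt k)^{-1}$-separated subset of $M$. The balls $B(x_i,k^{-1/2})$ have bounded overlap. Hence \eqref{bernstein} implies
$$
\sum_i|s(x_i)|^2\le C_2k^n\|s\|_2^2,\qquad\sup_M|s|\le2\max_i|s(x_i)|.
$$
Identify each fiber $L^k_{x_i}$ isometrically with $\C$, and let $v_i$ represent the functional $s\mapsto(C_2k^n)^{-1/2}s(x_i)$. Then \eqref{bessel} holds, and Theorem~\ref{flat} provides the required basis. If $L$ is positive, then $\dim H^0(M,L^k)\simeq k^n$ for large $k$, by Kodaira vanishing and the Riemann--Roch theorem. \qed

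\begin{cor}\label{holo}
The assertion of Theorem~\ref{main} holds for $\calP_k$.
\end{cor}

\begin{proof}
Take $M=\C P^n$ and $L=\mathcal O(1)$ with the Fubini--Study metric and normalized volume. Then $H^0(M,L^k)$ is $\calP_k$, with the same $L^2$ and sup norms.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

By Corollary~\ref{holo}, only $\calH_k$ remains. Write $d_k:=\dim\calH_k\simeq k^{2n}$. By \eqref{constant}, we may assume that $k$ is large in terms of $n$.

The argument of Section~\ref{sec3} is not enough here, because it would use about $k^{2n+1}$ sample points, far more than $d_k$. We localize in the space of great circles instead. The proof has three steps.

\subsection{Step I: Localization on great circles}

Let $\calG$ be the Grassmannian of $2$-planes in $\R^{2n+2}$, a compact manifold of dimension $4n$. If $\omega,\omega'\in\calG$ have orthonormal bases $(a,b)$, $(a',b')$ and principal angles $\theta_1,\theta_2\in[0,\pi/2]$, put
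$$
\dist(\omega,\omega')^2:=k\min_\pm|a\wedge b\pm a'\wedge b'|^2=2k(1-\cos\theta_1\cos\theta_2).
$$
This metric is comparable to $\sqrt k$ times a fixed Riemannian distance, and its diameter is at most $\sqrt{2k}$. Let $\nu$ be the invariant measure on $\calG$ of mass $d_k/2$. Then $\nu(B(\omega,R))\lesssim R^{4n}$. Also, for $\lambda\ge1$, a ball of radius $\lambda R$ contains $O(\lambda^{4n})$ points of any $R$-separated set.

Put $z_\omega:=a+\ii b$, and let the dot product be complex bilinear. Since $z_\omega\cdot z_\omega=0$, the real and imaginary parts of the Gaussian beam $(x\cdot z_\omega)^k$ lie in $\calH_k$. Their span depends only on $\omega$; let $\pi_\omega$ be the orthogonal projection onto it. Wick's formula for Gaussian moments, normalized by the case $z_\omega=z_{\omega'}$, gives
\begin{equation}\label{wick}
\int_\Sph(x\cdot z_\omega)^k\,\overline{(x\cdot z_{\omega'})^k}\,dx=\binom{k+n}n^{-1}\Bigl(\frac{z_\omega\cdot\overline{z_{\omega'}}}2\Bigr)^k.
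\end{equation}
Here $|z_\omega\cdot\overline{z_{\omega'}}|=|\cos\theta_1\pm\cos\theta_2|\le1+\cos\theta_1\cos\theta_2$, where the sign depends on the orientations. Consequently
\begin{equation}\label{decay}
\|\pi_\omega\pi_{\omega'}\|\le2\ee^{-\dist(\omega,\omega')^2/4}.
\end{equation}

The symmetric operator $\int\pi_\omega\,d\nu$ commutes with rotations and has trace $d_k$. By irreducibility it is the identity. Hence $f\mapsto(\pi_\omega f)_\omega$ embeds $\calH_k$ isometrically in
$$
\calK:=L^2(\calG,\nu;\calH_k),
$$
and from now on we regard $\calH_k$ as a subspace of $\calK$. The orthogonal projection $P_0$ onto it has kernel $\pi_\omega\pi_{\omega'}$. Functions on $\calG$, such as indicators $\chi_A$, act on $\calK$ by multiplication.

Let $Z_x\in\calH_k$ be the reproducing kernel, so that $f(x)=\langle f,Z_x\rangle$ and $\|Z_x\|^2=d_k$. By \eqref{wick}, there is an isometry of the range of $\pi_\omega$ onto $\C$ under which
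\begin{equation}\label{beam}
\pi_\omega Z_x=c_k(x\cdot z_\omega)^k,\qquad c_k^2=2\binom{k+n}n\simeq k^n.
\end{equation}
Let $\calL_x\subset\calG$ be the set of planes containing $x$. It is a real projective space of dimension $2n$. If $x_\omega$ denotes the projection of $x$ onto $\omega$, then $|x\cdot z_\omega|=|x_\omega|$ and
$$
\rho_x(\omega):=\dist(\omega,\calL_x)=\bigl(2k(1-|x_\omega|)\bigr)^{1/2}.
$$

For each $R\ge1$ fix a maximal $R$-separated set $\{\omega_i\}$ in $\calG$, whose points we call the \emph{centers at scale $R$}. Define
$$
A_i:=B(\omega_i,R)\setminus\bigcup_{l<i}B(\omega_l,R),\qquad
\Gamma_R(w):=\bigcup_i\{\omega:|\dist(\omega,\omega_i)-R|\le w\}.
$$
The cells $A_i$ partition $\calG$. The next lemma says that the shells forming $\Gamma_R(w)$ carry little of $Z_x$, for every $x$.

\begin{lem}\label{mass}
Let $x\in\Sph$, $\omega_0\in\calG$, $R\ge1$ and $B:=B(\omega_0,R)$. Then:
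\begin{enumerate}
\item[(i)] $\|\chi_BZ_x\|^2\lesssim k^nR^{2n}\ee^{-\rho_x(\omega_0)/R}$;
\item[(ii)] $\|\chi_{B\cap\Gamma_S(2S^{3/4})}Z_x\|^2\lesssim k^nR^{2n}S^{-1/4}$ whenever $1\le S\le\min\{R,\sqrt k/10\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega$ be a random plane with law $A\mapsto\|\chi_AZ_x\|^2/d_k$, and put $\rho:=\rho_x(\omega)$. By \eqref{beam}, the variable $u:=|x_\omega|^2$ has density proportional to $u^k(1-u)^{n-1}$ on $[0,1]$. Since $\rho^2\le2k(1-u)$, it follows that $\E\,\ee^{\rho^2/4}\lesssim1$.

Almost surely, the point of $\calL_x$ nearest to $\omega$ is $\omega^*:=\spn(x,\omega\cap x^\perp)$. The law of $\omega$ is invariant under the rotations fixing $x$. Hence, conditionally on $\rho$, the plane $\omega^*$ has the uniform law $\sigma$ on $\calL_x$. Note that $\sigma(B(\omega_0,r))\lesssim k^{-n}r^{2n}$ for all $r>0$.

If $\omega\in B$, then $\omega^*\in B(\omega_0,R+\rho)$ and $\rho_x(\omega_0)/R\le1+\rho$. So this event has probability at most a constant times
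$$
k^{-n}\ee^{-\rho_x(\omega_0)/R}\,\E\bigl[\ee^\rho(R+\rho)^{2n}\bigr]\lesssim k^{-n}R^{2n}\ee^{-\rho_x(\omega_0)/R}.
$$
This proves (i).

For (ii), put $w:=S^{3/4}$. In the same way, the event that $\omega\in B$ and $\rho>w$ has probability $O(k^{-n}R^{2n}\ee^{-w})$. It thus suffices to show that
\begin{equation}\label{shell}
\sigma\bigl(B(\omega_0,2R)\cap\Gamma_S(3w)\bigr)\lesssim k^{-n}R^{2n}w/S.
\end{equation}
The set $\calL_x\cap B(\omega_0,2R)$ is covered by $O((R/S)^{2n})$ balls of radius $S$. It therefore meets $O((R/S)^{2n})$ of the shells forming $\Gamma_S(3w)$. Fix one of these, with center $\omega_i$. There is $\xi\perp x$ with $|\xi|\le1$ such that
$$
\dist(\spn(x,y),\omega_i)^2=2k(1-|y\cdot\xi|)\qquad\text{for all unit vectors }y\perp x.
$$
On the shell this distance is at most $4S$, so $|y\cdot\xi|\ge1-8S^2/k\ge1/2$. Put $s:=y\cdot\xi/|\xi|$. On the shell, $1-|s|\le8S^2/k$, and $|s|$ lies in an interval of length $O(Sw/k)$. For uniform $y$, the density of $s$ is proportional to $(1-s^2)^{n-1}$. So the shell has $\sigma$-measure $O(k^{-n}S^{2n-1}w)$, and \eqref{shell} follows.
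\end{proof}

Next, the localized kernels form a set whose metric entropy does not grow with $k$.

\begin{lem}\label{entropy}
Let $\omega_0\in\calG$, $r\ge2$ and $0<\eta\le1$. The set $\{x\in\Sph:\rho_x(\omega_0)\le r\}$ can be split into at most $(r/\eta)^{C(n)}$ parts such that
$$
\|\chi_{B(\omega_0,r)}(Z_x-Z_{x'})\|\le\eta k^{n/2}
$$
whenever $x$ and $x'$ lie in the same part.
\end{lem}

\begin{proof}
Put $\delta:=r/\sqrt k$ and $z_0:=z_{\omega_0}=a+\ii b$. Write $x=s(a\cos t+b\sin t)+y$ with $s\ge0$ and $y\perp\omega_0$. Then $1-s\le\delta^2/2$ and $|y|\le\delta$. Hence
$$
\Theta(x):=\bigl(\ee^{\ii kt},\ \ee^{\ii t},\ y/\delta,\ (1-s)/\delta^2\bigr)
$$
ranges over a bounded set in a Euclidean space of dimension $2n+5$.

Let $\omega\in B(\omega_0,r)$ make principal angles $\theta_1,\theta_2$ with $\omega_0$. For a suitable orientation of $\omega$, we have $z_\omega=\alpha z_0+\beta\overline{z_0}+z'$, where $z'\perp\omega_0$ and
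$$
|\alpha|\le1,\qquad|\beta|=\tfrac12|\cos\theta_1-\cos\theta_2|\le\delta^2,\qquad|z'|^2=\sin^2\theta_1+\sin^2\theta_2\le\delta^2.
$$
Thus $(x\cdot z_\omega)^k=\ee^{\ii kt}q(x)^k$, where
$$
q(x):=s\alpha+s\beta\ee^{-2\ii t}+\ee^{-\ii t}\,y\cdot z'.
$$
We have $|q|\le1$ and $|q(x)-q(x')|\lesssim\delta^2|\Theta(x)-\Theta(x')|$. Since $k\delta^2=r^2$, formula \eqref{beam} gives
$$
\|\chi_{B(\omega_0,r)}(Z_x-Z_{x'})\|\lesssim k^{n/2}r^{2n+2}|\Theta(x)-\Theta(x')|.
$$
It remains to cut the range of $\Theta$ into cubes of side $c(n)\eta r^{-2n-2}$.
\end{proof}

The last lemma of this step uses Hopf fibrations. It is the reason why the dimension of the sphere must be odd in our proof.

\begin{lem}\label{hopf}
Let $1\le R\le3\sqrt k$. The centers at scale $R$ can be split into $O(k^nR^{-2n})$ classes such that every class $\mathcal C$ satisfies
$$
\sum_{\omega_i\in\mathcal C}\Bigl(1+\frac{\rho_x(\omega_i)}R\Bigr)^{-4n-1}\lesssim1,\qquad x\in\Sph.
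$$
\end{lem}

\begin{proof}
Let $\calJ_0$ be the standard complex structure, and fix a complex line $\ell_0=\spn(a,\calJ_0a)$ with $|a|=1$. For $\xi\in\ell_0^\perp$, let $g_\xi:=\exp(\xi a^{\mathsf T}-a\xi^{\mathsf T})$, a rotation. Consider the map
$$
\ell_0^\perp\times\C P^n\to\calG,\qquad(\xi,\ell)\mapsto g_\xi\ell.
$$
The tangent space of $\calG$ at $\ell_0$ consists of the real linear maps $\ell_0\to\ell_0^\perp$. Varying $\ell$ gives the complex linear maps, and varying $\xi$ gives the maps that vanish at $\calJ_0a$. These two subspaces are complementary. So the image of $\{|\xi|\le1\}\times\C P^n$ contains a neighborhood of $\ell_0$, and finitely many rotated copies of it cover $\calG$.

Now let $\xi$ run through a $c(n)R/\sqrt k$-net of the unit ball. The plane $g_\xi\ell$ is a complex line for $g_\xi\calJ_0g_\xi^{-1}$. We thus obtain $O(k^nR^{-2n})$ orthogonal complex structures $\calJ$ such that every plane lies within distance $R$ of a complex line for one of them. Assign each center to such a $\calJ$. This defines the classes.

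Fix $\calJ$ and $x$, and let $\ell_x:=\spn(x,\calJ x)$. If $\ell$ is a complex line for $\calJ$, then both principal angles between $\ell$ and $\ell_x$ have cosine $|x_\ell|$. Hence $\dist(\ell,\ell_x)\le\sqrt2\rho_x(\ell)$. For the centers in the class of $\calJ$, this gives $\dist(\omega_i,\ell_x)\lesssim R+\rho_x(\omega_i)$. Since only $O(\lambda^{4n})$ centers lie in $B(\ell_x,\lambda R)$ for $\lambda\ge1$, the sum is bounded.
\end{proof}

\subsection{Step II: The recursion over scales}

We measure locality by exponential weights, in the manner of Combes and Thomas \cite{CT1973}. For an operator $T$ on $\calK$ and $r>0$, let
$$
[T]_r:=\sup\bigl\{\|\ee^\varphi T\ee^{-\varphi}\|:\ \varphi:\calG\to\R,\ \Lip(\varphi)\le1/r\bigr\}.
$$
This norm is submultiplicative, invariant under adjoints, and nonincreasing in $r$. For $\lambda\ge1$, real Lipschitz functions $\psi$, and Borel sets $A,B\subset\calG$, we have
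\begin{align}
[T]_{\lambda r}&\le\|T\|^{1-1/\lambda}[T]_r^{1/\lambda},\label{three}\\
\|\psi T-T\psi\|&\le r\Lip(\psi)[T]_r,\label{comm}\\
\|\chi_AT\chi_B\|&\le\ee^{-\dist(A,B)/r}[T]_r.\label{off}
\end{align}
Indeed, after complexification, the norm of the entire function $\zeta\mapsto\ee^{\zeta\varphi}T\ee^{-\zeta\varphi}$ depends only on $\operatorname{Re}\zeta$. The three lines theorem gives \eqref{three}, and Cauchy's estimate at $\zeta=0$ gives \eqref{comm}. For \eqref{off}, take $\varphi=\dist(\cdot,B)/r$. Note also that $[P_0]_1\lesssim1$, by \eqref{decay} and Schur's test.

The next proposition splits off localized pieces from the range of a projection. What remains is concentrated on the shells.

\begin{prop}\label{cut}
There are absolute constants $K\ge1$ and $R_*\ge2$ with the following property. Let $R_*\le R\le3\sqrt k$, and let $P\le P_0$ be an orthogonal projection with $[P]_{K\sqrt R}\le2$. Then there are orthogonal projections $\Pi_i\le\chi_{A_i}$ of rank $O(R^{4n})$, one for each cell at scale $R$, and a partial isometry $U$ with $U^*U=\sum_i\Pi_i$ and $UU^*\le P$. With $P':=P-UU^*$, they satisfy:
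\begin{enumerate}
\item[(i)] $[U]_{KR}\le2$ and $[P']_{KR}\le2$;
\item[(ii)] $\|P'\chi_\Omega\|^2\lesssim R^{-1/4}$, where $\Omega:=\calG\setminus\Gamma_R(2R^{3/4})$;
\item[(iii)] $P'=0$ if $R=3\sqrt k$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $w:=R^{3/4}$ and $\varepsilon:=4KR^{-1/4}$. Once $K$ is fixed, we take $R_*$ so large that $\varepsilon\le1/4$. Then $K\sqrt R\le R$, and so $[P]_R\le2$. The choice of $K$ below uses only these two bounds.

The sets $B_i:=A_i\setminus\Gamma_R(w)$ are at mutual distance at least $w$. Let
$$
\chi:=\sum_i\chi_{B_i},\qquad T:=\sum_i\chi_{B_i}P\chi_{B_i}.
$$
Any assignment of signs to the $B_i$ extends to a function $\psi$ on $\calG$ with $\Lip(\psi)\le2/w$. By \eqref{comm}, $\|\chi\psi P\psi\chi-\chi P\chi\|\le\varepsilon$. Averaging over the signs gives the first of the two estimates
\begin{equation}\label{almost}
\|T-\chi P\chi\|\le\varepsilon,\qquad\|(1-\chi)P\chi_\Omega\|\le\varepsilon.
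\end{equation}
The second follows from \eqref{comm} with $\psi=(1-\dist(\cdot,\Omega)/w)_+$, which equals $1$ on $\Omega$ and $0$ on $\Gamma_R(w)$.

Let $\Pi_i$ be the spectral projection of $\chi_{B_i}P\chi_{B_i}$ for the interval $[1/2,1]$. Its rank is at most $2\tr(\chi_{B_i}P_0\chi_{B_i})=4\nu(B_i)\lesssim R^{4n}$. The sum $\Pi:=\sum_i\Pi_i$ is the corresponding spectral projection of $T$. By \eqref{almost}, the operator $D:=\Pi-\Pi P\Pi$ has norm at most $1/2+\varepsilon\le3/4$. Define
$$
U:=P\Pi(I-D)^{-1/2}.
$$
Since $D$ commutes with $\Pi$ and $\Pi P\Pi=\Pi(I-D)$, we have $U^*U=\Pi$. The range of $U$ is that of $P\Pi$. Hence $UU^*\le P$ and $P'\Pi=0$.

The operator $\Pi$ is block diagonal and $B_i\subset B(\omega_i,R)$. Therefore $[\Pi]_R\le\ee^2$ and $[D]_R\le\ee^2+2\ee^4$. By \eqref{three}, $[D]_{K_1R}\le7/8$ for an absolute constant $K_1\ge1$. The binomial series then bounds $[U]_{K_1R}$, and hence $[P']_{K_1R}$, by absolute constants. Since $\|U\|,\|P'\|\le1$, another use of \eqref{three} gives (i) with an absolute $K$.

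For (ii), let $f=\chi_\Omega f$ be a unit vector, and put $g:=f-\Pi f$. Then $g=\chi g$ and $P'f=P'g$. Since $s\le2(s-s^2)$ on $[0,1/2]$, the spectral theorem and \eqref{almost} give
$$
\|P'f\|^2\le\|Pg\|^2\le\langle Tg,g\rangle+\varepsilon\le2\langle(T-T^2)f,f\rangle+\varepsilon.
$$
By \eqref{almost} again,
$$
\langle(T-T^2)f,f\rangle\le\|Pf\|^2-\|\chi Pf\|^2+3\varepsilon=\|(1-\chi)Pf\|^2+3\varepsilon\le4\varepsilon.
$$
This proves (ii). Finally, if $R=3\sqrt k$, there is a single cell and $\Gamma_R(w)$ is empty. Then $\Pi=U=P$, which proves (iii).
\end{proof}

Enlarge $R_*$, depending on $n$, so that $[P_0]_{K\sqrt{R_*}}\le2$. This is possible by \eqref{three}.

\begin{alg}\label{alg2}
\begin{enumerate}
\item[$\bullet$] Choose scales $R_1<\dots<R_J=3\sqrt k$ with $R_{j+1}=R_j^2$ and $R_*\le R_1<R_*^2$.
\item[$\bullet$] Given $P_{j-1}$, apply Proposition~\ref{cut} with $R=R_j$. Call the resulting operators $\Pi_{j,i}$ and $U_j$, and put $P_j:=P_{j-1}-U_jU_j^*$. Let $E_{j,i}$ be the range of $U_j\Pi_{j,i}$.
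\end{enumerate}
\end{alg}

Part (i) of the proposition keeps the recursion going, and part (iii) gives the orthogonal decomposition
\begin{equation}\label{decomp}
\calH_k=\bigoplus_{j=1}^J\bigoplus_iE_{j,i}.
\end{equation}
This is the scheme \eqref{scheme} with ${\bf F}_j(x)=Z_x-P_jZ_x$ and ${\bf G}_j(x)=U_jU_j^*Z_x$. Let ${\bf G}_{j,i}(x):=U_j\Pi_{j,i}U_j^*Z_x$ be the component of the increment in $E_{j,i}$. As in Proposition~\ref{growth}, we gain a power at every point.

\begin{prop}\label{kernel}
Fix $j$, and put $R:=R_j$, $\Lambda:=k^{n/2}R^n$ and $c:=1/(4K)$. For every center $\omega_i$ at scale $R$ and every $x\in\Sph$:
\begin{enumerate}
\item[(i)] $\|{\bf G}_{j,i}(x)\|\lesssim\Lambda R^{-1/32}\ee^{-c\rho_x(\omega_i)/R}$;
\item[(ii)] $\|\Pi_{j,i}U_j^*(1-\chi_{B(\omega_i,R^2)})Z_x\|\lesssim\Lambda\ee^{-cR}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first claim that every cell $A_l$ at scale $R$ satisfies
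\begin{equation}\label{gain}
\|P_{j-1}\chi_{A_l}Z_x\|\lesssim\Lambda R^{-1/16}.
\end{equation}
For $j=1$ this follows from Lemma~\ref{mass}(i), because $R_1\lesssim1$. For $j\ge2$, let $S:=R_{j-1}=\sqrt R$. As $k$ is large, $S\le\sqrt k/10$. On the part of $A_l$ inside $\Gamma_S(2S^{3/4})$, use Lemma~\ref{mass}(ii). On the rest, use Proposition~\ref{cut}(ii) at scale $S$ together with Lemma~\ref{mass}(i). Both contributions are $O(\Lambda S^{-1/8})$, which proves \eqref{gain}.

Put $\Delta_l:=\dist(\omega_i,\omega_l)/R$. By \eqref{off}, Proposition~\ref{cut}(i) and Lemma~\ref{mass}(i),
\begin{equation}\label{tail}
\|\Pi_{j,i}U_j^*\chi_{A_l}\|\,\|\chi_{A_l}Z_x\|\lesssim\Lambda\ee^{-4c\Delta_l}\ee^{-\rho_x(\omega_l)/(2R)}.
\end{equation}
A cell that meets the complement of $B(\omega_i,R^2)$ has $\Delta_l\ge R-1$. Summing \eqref{tail} over these cells gives (ii).

Since $U_j^*=U_j^*P_{j-1}$, both \eqref{gain} and \eqref{tail} bound $\|\Pi_{j,i}U_j^*\chi_{A_l}Z_x\|$. Take their geometric mean and use $\rho_x(\omega_i)\le\rho_x(\omega_l)+R\Delta_l$. This gives
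$$
\|\Pi_{j,i}U_j^*\chi_{A_l}Z_x\|\lesssim\Lambda R^{-1/32}\ee^{-c\Delta_l}\ee^{-c\rho_x(\omega_i)/R}.
$$
Summing over $l$ proves (i).
\end{proof}

\subsection{Step III: Construction of the basis}

We now attach to each piece $E_{j,i}$ a polynomial on the unit circle. Its signs are chosen at random, as in Salem and Zygmund \cite{SZ1954}. Thanks to Lemma~\ref{entropy}, this costs $\sqrt{\log R_j}$ rather than $\sqrt{\log k}$.

\begin{lem}\label{signs}
In the notation of Proposition~\ref{kernel}, each nonzero $E_{j,i}$ has an orthonormal basis $g_0,\dots,g_{m-1}$ such that, for all $x\in\Sph$ and $|\zeta|=1$,
$$
\Bigl|\sum_{a=0}^{m-1}g_a(x)\zeta^a\Bigr|\lesssim\sqrt{\log R}\;\beta(x),\qquad
\beta(x):=\Lambda R^{-1/32}\Bigl(1+\frac{\rho_x(\omega_i)}R\Bigr)^{-4n-1}.
$$
\end{lem}

\begin{proof}
Start with any orthonormal basis $\{g_a\}$, and recall that $m\lesssim R^{4n}$. The numbers $g_a(x)$ are the coordinates of ${\bf G}(x):={\bf G}_{j,i}(x)$ in this basis. For signs $\epsilon_a$, put $p(x,\zeta):=\sum_a\epsilon_ag_a(x)\zeta^a$.

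Suppose that $\rho_x(\omega_i)>R^2$. Then $\sqrt m\lesssim(\rho_x(\omega_i)/R)^{2n}$. Whatever the signs are, Proposition~\ref{kernel}(i) gives $|p(x,\zeta)|\le\sqrt m\,\|{\bf G}(x)\|\lesssim\beta(x)$.

On the set where $\rho_x(\omega_i)\le R^2$, we have $\beta(x)\gtrsim k^{n/2}R^{-4n-1}$. Apply Lemma~\ref{entropy} with $r=R^2$ and $\eta=R^{-6n-1}$, and use Proposition~\ref{kernel}(ii). The set splits into $R^{O(1)}$ parts, on each of which
$$
\|{\bf G}(x)-{\bf G}(x')\|\lesssim k^{n/2}R^{-6n-1}\lesssim\beta(x)/\sqrt m.
$$
Pick one point $x'$ in each part. By Hoeffding's inequality and a union bound over $R^{O(1)}$ events, there are signs such that
$$
|p(x',\zeta)|\lesssim\sqrt{\log R}\,\|{\bf G}(x')\|
$$
for all these $x'$ and all $m^2$-th roots of unity $\zeta$. Since $|\partial_\zeta p(x',\zeta)|\le m^{3/2}\|{\bf G}(x')\|$, the estimate extends to all $|\zeta|=1$. For $x$ in the same part as $x'$, we conclude that
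$$
|p(x,\zeta)|\le|p(x',\zeta)|+\sqrt m\,\|{\bf G}(x)-{\bf G}(x')\|\lesssim\sqrt{\log R}\,\bigl(\|{\bf G}(x)\|+\beta(x)\bigr).
$$
By Proposition~\ref{kernel}(i), $\|{\bf G}(x)\|\lesssim\beta(x)$. So $\{\epsilon_ag_a\}$ is the required basis.
\end{proof}

It remains to mix the pieces within each class by a Fourier matrix, as is done for peak sections in \cite{Shiffman2015,MOC2015}.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $j$, put $R:=R_j$, and let $\mathcal C$ be one of the classes of Lemma~\ref{hopf}. Let $E_{\mathcal C}:=\bigoplus_{\omega_i\in\mathcal C}E_{j,i}$, and suppose that its dimension $N$ is positive. Write the bases from Lemma~\ref{signs} one after another, each in its own order, to get an orthonormal basis $g_0,\dots,g_{N-1}$ of $E_{\mathcal C}$. Define
$$
f_l:=\frac1{\sqrt N}\sum_{a=0}^{N-1}\Bigl(\cos\frac{2\pi la}N+\sin\frac{2\pi la}N\Bigr)g_a,\qquad0\le l<N.
$$
The matrix here is real and orthogonal, so $\{f_l\}$ is again an orthonormal basis of $E_{\mathcal C}$. With $\zeta:=\ee^{2\pi\ii l/N}$, we have
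$$
f_l=N^{-1/2}\operatorname{Re}\Bigl[(1-\ii)\sum_ag_a\zeta^a\Bigr].
$$
Split this sum into the blocks belonging to the spaces $E_{j,i}$. Lemmas~\ref{signs} and \ref{hopf} give $\|f_l\|_\infty\lesssim N^{-1/2}\Lambda R^{-1/32}\sqrt{\log R}$. Hence
$$
\sum_{l=0}^{N-1}\|f_l\|_\infty^2\lesssim k^nR^{2n}\cdot R^{-1/16}\log R.
$$

There are $O(k^nR^{-2n})$ classes at scale $R$. By \eqref{decomp}, the functions obtained from all classes and all scales form an orthonormal basis $\mathcal F$ of $\calH_k$, and
$$
\sum_{f\in\mathcal F}\|f\|_\infty^2\lesssim k^{2n}\sum_{j=1}^JR_j^{-1/16}\log R_j\lesssim d_k,
$$
because $R_1\ge2$ and $R_{j+1}=R_j^2$. Lemma~\ref{absorb}, applied to the sup norm, turns $\mathcal F$ into an orthonormal basis of $\calH_k$ bounded by a constant depending only on $n$. Together with Corollary~\ref{holo}, this proves the first assertion. The second follows by taking the union of the bases of $\calH_k$ over all $k$.
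\end{proof}

\begin{thebibliography}{99}

\bibitem{BP2009}
K. M. Ball and M. Prodromou, \emph{A sharp combinatorial version of Vaaler's theorem}, Bull. Lond. Math. Soc. \textbf{41} (2009), 853--858.

\bibitem{Bourgain1985}
J. Bourgain, \emph{Applications of the spaces of homogeneous polynomials to some problems on the ball algebra}, Proc. Amer. Math. Soc. \textbf{93} (1985), 277--283.

\bibitem{Bourgain2016}
J. Bourgain, \emph{On uniformly bounded bases in spaces of holomorphic functions}, Amer. J. Math. \textbf{138} (2016), 571--584.

\bibitem{BL2013}
N. Burq and G. Lebeau, \emph{Injections de Sobolev probabilistes et applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 917--962.

\bibitem{CT1973}
J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem{HXZ2026}
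B. Hu, J. Xiao and X. Zhou, \emph{On the growth of Bloch functions}, preprint (2026), arXiv:2607.23399.

\bibitem{MOC2015}
J. Marzo and J. Ortega-Cerd\`a, \emph{Uniformly bounded orthonormal polynomials on the sphere}, Bull. Lond. Math. Soc. \textbf{47} (2015), 883--891.

\bibitem{Olevskii1975}
A. M. Olevski\u{\i}, \emph{Fourier Series with Respect to General Orthogonal Systems}, Springer, 1975.

\bibitem{OP1975}
R. I. Ovsepian and A. Pe\l czy\'nski, \emph{On the existence of a fundamental total and bounded biorthogonal sequence in every separable Banach space, and related constructions of uniformly bounded orthonormal systems in $L^2$}, Studia Math. \textbf{54} (1975), 149--159.

\bibitem{Prekopa1973}
A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{RW1983}
J. Ryll and P. Wojtaszczyk, \emph{On homogeneous polynomials on a complex ball}, Trans. Amer. Math. Soc. \textbf{276} (1983), 107--116.

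\bibitem{SZ1954}
R. Salem and A. Zygmund, \emph{Some properties of trigonometric series whose terms have random signs}, Acta Math. \textbf{91} (1954), 245--301.

\bibitem{Shiffman2015}
B. Shiffman, \emph{Uniformly bounded orthonormal sections of positive line bundles on complex manifolds}, Contemp. Math. \textbf{644} (2015), 227--240.

\bibitem{TZ2002}
J. A. Toth and S. Zelditch, \emph{Riemannian manifolds with uniformly bounded eigenfunctions}, Duke Math. J. \textbf{111} (2002), 97--132.

\bibitem{VanderKam1997}
J. M. VanderKam, \emph{$L^\infty$ norms and quantum ergodicity on the sphere}, Int. Math. Res. Not. (1997), no.~7, 329--347.

\end{thebibliography}

\end{document}
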